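# Integrability and smooth rigidity for automorphisms and birational maps of complex surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kummer examples and monomial maps are the only loxodromic automorphisms of projective or affine surfaces whose saddle orbits all have the same unstable Lyapunov exponent. The same holds for birational maps satisfying the Bedford–Diller condition. This answers a question of Cantat and Dujardin.

We also show that $C^1$ conjugate automorphisms of projective surfaces with a non-real multiplier are birationally conjugate, up to complex conjugation, unless they are Kummer examples, and that only integrable maps have a locally real-analytic stable direction. The common tool is an algebraization theorem for pairs of laminar currents.

## 1. Introduction

### 1.1. Integrable maps

Let $f$ be a birational self-map of a smooth complex projective surface $X$. We assume that $f$ is *loxodromic*: its dynamical degree $\lambda=\lambda_1(f)$ is larger than 1.

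We call $f$ *integrable* if it is birationally conjugate to the map induced on $G/\Gamma$ by an affine automorphism of $G$. Here $G$ is an abelian surface or $\mathbf C^\times\times\mathbf C^\times$, and $\Gamma$ is a finite group of affine automorphisms. These are the Kummer examples and the monomial maps, the counterparts of Lattès, Chebyshev and power maps.

In [CD1], Cantat and Dujardin show in several ways that polynomial automorphisms of $\mathbf C^2$ cannot imitate integrable maps. They use escape rate functions and a theorem of Bedford and Kim on fixed points, and they ask what happens on other surfaces, where integrable maps do exist. We treat projective and affine surfaces together.

Throughout the paper, $f$ satisfies the *Bedford–Diller condition* [BD]
$$\sum_{n\ge0}\lambda^{-n}\,\big|\log \operatorname{dist}\big(f^n(I(f^{-1})),I(f)\big)\big|<\infty ,$$
where $I(\cdot)$ is the indeterminacy set. This is automatic for automorphisms of projective surfaces. Up to iteration and birational conjugacy, it also holds for automorphisms of normal affine surfaces (see §5.2) and for all loxodromic maps defined over a number field [JR].

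Such a map has a canonical measure of maximal entropy $\mu$. We write $\mathrm S(f)$ for the set of saddle points in its homoclinic class (§3.1); this set accumulates on all of $\operatorname{Supp}\mu$. If $q$ is a saddle of period $n$, with multipliers $u(q)$ and $s(q)$, its unstable Lyapunov exponent is $\frac1n\log|u(q)|$.

**Theorem A.** *The following properties are equivalent.*

1. *The map $f$ is integrable.*
2. *All but finitely many points of $\mathrm S(f)$ have the same unstable Lyapunov exponent.*
3. *There are $\chi\in\mathbf R$ and $c\geq 0$ such that $\log|u(q)|\in n\chi+c\mathbf Z$ for all but finitely many $q\in \mathrm S(f)$, where $n$ is the period of $q$.*

The one-dimensional model is due to Zdunik [Z]; see also Ji and Xie [JX]. On compact surfaces, Cantat and Dupont [CDu] and Filip and Tosatti [FT] characterize Kummer examples by the absolute continuity of $\mu$, which prescribes the extremal value $\frac12\log\lambda$ for its exponent. Theorem A prescribes no value. In $\mathbf C^2$, the existence of two distinct exponents is proved in [CD1, §8.2] for hyperbolic maps whose Julia set is not totally disconnected.

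**Corollary B.** *Let $f$ be a loxodromic automorphism of a normal affine surface $X_0$. Assume that all but finitely many of its saddle points have the same unstable Lyapunov exponent. Then $X_0$ is isomorphic to $\mathbf C^\times\times\mathbf C^\times$ or to its quotient by $(x,y)\mapsto(1/x,1/y)$.*

This answers the question of [CD1, §2.6] for normal surfaces. There, the unstable multipliers are assumed to equal $\pm\lambda^n$.

### 1.2. Smooth conjugacies

We denote by $(\overline Y,\overline g)$ the complex conjugate of $(Y,g)$.

**Theorem C.** *Let $f$ and $g$ be loxodromic automorphisms of smooth projective surfaces $X$ and $Y$, conjugate by a $C^1$ diffeomorphism $h$. Assume that some point of $\mathrm S(f)$ has a non-real multiplier. Then either $f$ and $g$ are both integrable, or $h$ coincides $\mu$-almost everywhere with a birational conjugacy from $(X,f)$ to $(Y,g)$ or to $(\overline Y,\overline g)$.*

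For K3 and Enriques surfaces, the birational conjugacy is an isomorphism. Theorem A of [CD1] is the analogous result in $\mathbf C^2$, for real-analytic conjugacies and a saddle with two non-real multipliers. The finiteness of $C^1$ conjugacy classes of Hénon maps is proved in [CD2].

### 1.3. Invariant foliations

Maps that preserve a global holomorphic foliation are integrable, by Cantat and Favre [CF]. We show that a germ of line field is enough.

**Theorem D.** *Let $p\in \mathrm S(f)$. Assume that some neighborhood of $p$ carries a real-analytic field of complex lines that is tangent to the global stable manifold $W^s(p)$ wherever it meets it. Then $f$ is integrable.*

In $\mathbf C^2$, global real-analytic foliations are excluded in [CD1, Theorem B], and local ones under additional assumptions.

### 1.4. Algebraization

The three theorems are proved by the same scheme. We construct an object that is holomorphic along the stable and unstable manifolds of one saddle, and we show that it is algebraic.

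The second step involves no dynamics. Theorem 2.1 says that if two positive closed currents of bidimension $(1,1)$ in $\mathbf P^N$ contain two families of disks forming a grid, then these disks lie on an algebraic surface. It can be seen as a transcendental version of the rigidity of doubly ruled surfaces used by Guth and Katz [GK]. Its proof combines a laminated form of the Bernstein–Siciak cross theorem [Si] (compare Journé's lemma [Jo]) with Siegel's dimension count.

The first step uses asymptotic expansions along homoclinic orbits. This idea comes from [EvS, JX], and its first order in dimension two is [CD1, §6]. What we need is the mixed term of order $(s/u)^n$, which has no one-dimensional counterpart.

### 1.5. Plan of the paper

Section 2 proves the algebraization theorem, and Section 3 applies it to stable and unstable manifolds. Section 4 contains the homoclinic expansions and the proof of Theorem D. Theorem A and Corollary B are proved in Section 5, and Theorem C in Section 6.

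We write $\mathbb D_r$ for the disk of radius $r$, and $\mathbb D=\mathbb D_1$. The letter $C$ denotes constants that may change from line to line.

## 2. Grids of holomorphic disks

### 2.1. Statement

A *vertical graph* in $\mathbb B=\mathbb D^2$ is a curve $\{x=\xi(y)\}$, with $\xi$ holomorphic on $\mathbb D$, $|\xi|\le 1/2$ and $|\xi'|\le1/2$. *Horizontal graphs* $\{y=\eta(x)\}$ are defined symmetrically. A vertical graph $L$ and a horizontal graph $M$ meet transversally in a single point.

A *grid* consists of a compact family $\mathcal L$ of disjoint vertical graphs, a compact family $\mathcal M$ of disjoint horizontal graphs, and non-zero finite measures $m_{\mathcal L}$, $m_{\mathcal M}$ on them. We require the existence of $\delta_1,\delta_2>0$ such that, for almost every pair $(L,M)$:

- the measure induced by $m_{\mathcal L}$ on $M$ has pointwise dimension $\delta_1$ at $L\cap M$;
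- the measure induced by $m_{\mathcal M}$ on $L$ has pointwise dimension $\delta_2$ at $L\cap M$.

**Theorem 2.1.** *Suppose that almost every leaf of a grid carries a holomorphic map $\Theta_L:L\to\mathbf P^N$ or $\Theta_M:M\to \mathbf P^N$, depending measurably on the leaf, and that these maps agree at the crossing points. Assume that each of the currents*
$$\int(\Theta_L)_*[L]\,dm_{\mathcal L},\qquad \int(\Theta_M)_*[M]\,dm_{\mathcal M}$$
*is dominated by a positive closed current on $\mathbf P^N$. Then there is an algebraic subvariety of dimension at most 2 that contains $\Theta(L\cap M)$ for a set of pairs $(L,M)$ of positive measure.*

### 2.2. Localization

By Lusin's theorem, we may assume that $\Theta$ depends continuously on the leaf. Pick a typical pair $(L_0,M_0)$. Near $L_0\cap M_0$, take coordinates $(x,y)\in\mathbb D_4^2$ in which $L_0=\{x=0\}$ and $M_0=\{y=0\}$. Nearby leaves are written
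$$L_a=\{x=\xi_a(y)\},\quad M_b=\{y=\eta_b(x)\},\qquad \xi_a(0)=a,\quad \eta_b(0)=b.$$

We choose this chart very small compared with $\mathbb B$. Then $\Theta$ maps all these leaves into a bounded subset of an affine chart $\mathbf C^N$. Moreover, Harnack's inequality, applied to $-\log|\xi_a-\xi_{a'}|$ on the original leaves, gives for small $a,a'$
$$|a-a'|^{1.01}\le|\xi_a(y)-\xi_{a'}(y)|\le|a-a'|^{0.99}\qquad(|y|<4).\tag{2.1}$$

Fix a small $\varepsilon>0$. By Egorov's theorem and the density theorem, there is a set $E$ of parameters $a$ with two properties:

- every disk of small radius $t$ meets $E$ in measure at most $t^{\delta_1-\varepsilon}$;
- the set $E_r=E\cap\mathbb D_r$ has measure at least $r^{\delta_1+\varepsilon}$ for small $r$.

Let $m_r$ be the normalized measure on $E_r$, and put $\kappa=\delta_1/2$. If $\varepsilon$ is small enough, then for small $r$
$$\sup_a\int|a-a'|^{-\kappa}\,dm_r(a')\le r^{-1.01\kappa}.\tag{2.2}$$
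The same construction provides sets $F_r$ of parameters $b$.

Set $\rho=r^{0.99}$. By (2.1), the leaves indexed by $E_r$ lie in $\{|x|\le\rho\}$, and those indexed by $F_r$ lie in $\{|y|\le\rho\}$. So all their crossings lie in $\overline{\mathbb D}_\rho^2$.

### 2.3. A cross theorem

**Lemma 2.2.** *If $r$ is small enough, there is a constant $C_r$ with the following property. Let $E'\subset E_r$ and $F'\subset F_r$ have normalized measure at least $1/2$. Let $\varphi$ be a function on the union of the corresponding leaves in $\mathbb D_2^2$, holomorphic on each leaf, with $|\varphi|\le1$. Then a unique holomorphic function on $\mathbb D_{2\rho}^2$ agrees with $\varphi$ on these leaves, and it is bounded by $C_r$.*

*Proof.* Uniqueness is clear, since infinitely many leaves accumulate inside $\mathbb D_{2\rho}^2$.

**Step 1: choice of leaves.** Pick $a_1,a_2,\dots$ independently at random in $E'$, and put $I=2r^{-1.01\kappa}$. By (2.2), for $j\le n$ the product $\prod_{i\le n,\,i\ne j}|a_i-a_j|^{-\kappa}$ has expectation at most $I^{n-1}$. So it exceeds $(10I)^{n-1}$ with probability at most $10^{1-n}$.

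Since $\sum_{n\ge2}n10^{1-n}<1$, there is a sequence for which this never happens. Writing $\xi_i=\xi_{a_i}$, we get from (2.1), for small $r$,
$$\prod_{i\le n,\ i\ne j}|\xi_i(y)-\xi_j(y)|\ge\rho^{3n/2}\qquad(j\le n).\tag{2.3}$$
Choose leaves $\eta_1,\eta_2,\dots$ from $F'$ in the same way.

**Step 2: interpolation.** Put
$$P_n=\prod_{i\le n}(x-\xi_i(y)),\qquad Q_n=\prod_{j\le n}(y-\eta_j(x)).$$
The curve $\{P_nQ_n=0\}$ is nodal, so $\varphi$ is holomorphic on it. By Cartan's theorem, $\varphi$ extends from this curve to a holomorphic function $\varphi_n$ on $\mathbb D_2^2$.

Expand $g=\varphi_n/(P_nQ_n)$ in a Laurent series on $\{1/2<|x|,|y|<2\}$. Subtracting a holomorphic multiple of $P_nQ_n$ from $\varphi_n$, we may assume that each monomial of $g$ has a negative exponent. Then $g=g_1+g_2-g_{12}$, where $g_1$, $g_2$ and $g_{12}$ collect the monomials with a negative exponent in $x$, in $y$, and in both.

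For fixed $x$, the function $g_2$ is the polar part of $g(x,\cdot)$:
$$g_2(x,y)=\sum_{j\le n}\frac{\varphi(x,\eta_j(x))}{P_n(x,\eta_j(x))\prod_{i\ne j}(\eta_j(x)-\eta_i(x))}\cdot\frac1{y-\eta_j(x)} .$$
By (2.3), $|g_2|\le C^n\rho^{-3n/2}$, with $C$ absolute. The same bound holds for $g_1$. It holds for $g_{12}$ on the unit torus, by Cauchy's formula applied to $g_2$. The maximum principle then gives $|\varphi_n|\le C^n\rho^{-3n/2}$ on $\mathbb D^2$.

**Step 3: convergence.** The difference $\varphi_{n+1}-\varphi_n$ is divisible by $P_nQ_n$. The quotient is bounded by $C^n\rho^{-3(n+1)/2}$ on the unit torus, hence on $\mathbb D^2$. On $\mathbb D_{2\rho}^2$ we have $|P_nQ_n|\le(3\rho)^{2n}$, so
$$|\varphi_{n+1}-\varphi_n|\le\rho^{-3/2}(C\rho^{1/2})^n .$$
For small $r$, the sequence converges on $\mathbb D_{2\rho}^2$, with a bound that depends only on $r$. The limit agrees with $\varphi$ on the chosen leaves. Any other leaf crosses infinitely many of these inside $\overline{\mathbb D}_\rho^2$, so the limit agrees with $\varphi$ on it too. ∎

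### 2.4. Proof of Theorem 2.1

We now fix $r$, and let constants depend on it. By Lemma 2.2, $\Theta$ extends to a holomorphic map $\widehat\Theta:\mathbb D_{2\rho}^2\to\mathbf C^N$. We claim that every polynomial $R$ of degree at most $D\geq1$ satisfies
$$\sup_{\mathbb D^2_{2\rho}}|R\circ\widehat\Theta|\le e^{CD}\sup_{\mathbb D^2_\rho}|R\circ\widehat\Theta| .\tag{2.4}$$

Normalize $R$ so that $|R\circ\widehat\Theta|\le1$ on $\mathbb D_\rho^2$, and put
$$w=\frac1{2D}\log\big((1+\|z\|^2)^D+|R(z)|^2\big).$$
Then $w\ge0$, and $w\circ\Theta\le C$ at all crossings. The form $dd^cw$ extends to a smooth positive form on $\mathbf P^N$ in the Fubini–Study class. Its integral against a closed current therefore does not depend on $R$.

By the domination hypothesis, the Riesz mass of $w\circ\Theta_{M_b}$ has bounded average over $b\in F_r$. So this mass is at most $C$ for all $b$ in a set $F'\subset F_r$ of normalized measure at least $1/2$.

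For $b\in F'$, use $x$ as a coordinate on $M_b$ and write $w\circ\Theta=H-\mathsf G$ on $\mathbb D_3$. Here $H\geq0$ is harmonic and $\mathsf G$ is a Green potential of mass at most $C$. By (2.1) and (2.2), the image of $m_r$ under $a\mapsto L_a\cap M_b$ has a bounded logarithmic potential, uniformly in $b$. By Fubini's theorem, $\mathsf G\le C$ at some crossing, and so $H\le C$ there. Harnack's inequality gives $H\le C$ on $\mathbb D_2$. Thus $|R\circ\Theta|\le e^{CD}$ on $M_b\cap\mathbb D_2^2$.

The same argument applies to the vertical leaves, and Lemma 2.2 yields (2.4).

By (2.4) and the Schwarz lemma, $R\circ\widehat\Theta$ is either identically zero or vanishes to order at most $CD$ at the origin. So the space of such functions has dimension $O(D^2)$. The Zariski closure of the image of $\widehat\Theta$ therefore has dimension at most 2. ∎

## 3. Lifts of stable and unstable manifolds

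### 3.1. Pesin boxes

An orbit, or a piece of orbit, is *regular* if $f$ is a local biholomorphism at each of its points. All periodic and homoclinic orbits below are regular.

We use the following facts. They are proved in [Ca] for automorphisms and in [BD, Du] in general, by the method of [BLS1, BLS2]; see also the summary in [CD1, Appendix A].

**(P1)** The measure $\mu$ is mixing and hyperbolic, and it gives no mass to algebraic curves.

**(P2)** Almost every point lies in a *Pesin box* $\mathcal P$ of positive measure and arbitrarily small diameter. This is the set of crossings of a grid $(\mathcal L,\mathcal M)$ of local stable and unstable manifolds, in a coordinate bidisk $\mathbb B$. The measure $\mu|_{\mathcal P}$ is proportional to the product of its marginals $m_{\mathcal L}$ and $m_{\mathcal M}$. The dimensions $\delta_i$ are given by Young's formula, as $\log\lambda$ divided by the absolute values of the exponents of $\mu$.

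**(P3)** For large $n$, the set $\mathcal P_n=\mathcal P\cap f^{-n}\mathcal P$ is covered by disjoint components of $\mathbb B\cap f^{-n}\mathbb B$, called *branches*, on which the first $n$ iterates are regular. Each branch $\mathsf b$ has the following properties.

- It satisfies $\mu(\mathsf b\cap\mathcal P_n)\le\lambda^{-n}\mu(\mathcal P)$.
- If $M$ is a horizontal graph, then $f^n(M\cap\mathsf b)$ is a horizontal graph, exponentially close to $W^u_{\rm loc}(f^n(z))$ for every $z\in\mathsf b\cap\mathcal P_n$. The symmetric statement holds for vertical graphs.
- It contains a saddle point fixed by $f^n$, whose local invariant manifolds cross $\mathbb B$ as graphs.

We define $\mathrm S(f)$ as the set of saddles that are homoclinically related to the saddle of some branch. It accumulates on all of $\operatorname{Supp}\mu$, so it is Zariski dense.

Let $p\in\mathrm S(f)$. When working with $p$, we write $f$ for its first return iterate unless stated otherwise. Put $u=u(p)$ and $s=s(p)$. Let $\psi^u,\psi^s:\mathbf C\to X$ be the entire curves that parametrize its invariant manifolds, with
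$$\psi^u(u\zeta)=f(\psi^u(\zeta)),\qquad\psi^s(s\zeta)=f(\psi^s(\zeta)).$$
By the inclination lemma and (P3), $W^u(p)$ contains infinitely many horizontal graphs of some Pesin box, and $W^s(p)$ contains infinitely many vertical ones. In particular both curves are Zariski dense.

Let $H$ be the set of transverse homoclinic points of $p$. Iterating $\tau\in H$ into the local invariant manifolds defines numbers $x_\tau,y_\tau\in\mathbf C^\times$ with
$$\tau=\psi^u(x_\tau)=\psi^s(y_\tau).$$

### 3.2. Growth

We denote by $T(\phi,r)$ the Nevanlinna characteristic of an entire curve $\phi$.

**Lemma 3.1.** *For every regular saddle fixed point, $T(\psi^u,|u|^n)=O(\lambda^n)$. If $\psi^u$ is Zariski dense, the same bound holds for every lift $\ell:\mathbf C\to\mathbf P(TX)$ of $\psi^u$ such that $\ell(u\zeta)=df(\ell(\zeta))$. The symmetric statements hold for $\psi^s$.*

*Proof.* Choose smooth representatives $\omega_\theta$ of the classes $\theta\in H^{1,1}(X)$, linearly in $\theta$. Write $f^*\omega_\theta=\omega_{f^*\theta}+dd^c\gamma_\theta$, with $\gamma_\theta$ linear in $\theta$ and smooth outside $I(f)$. For a Kähler class $\theta$,
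$$(f^n)^*\omega_\theta=\omega_{f^{n*}\theta}+dd^cg_n,\qquad g_n=\sum_{j<n}\gamma_{f^{j*}\theta}\circ f^{n-1-j}.$$
By [DF], $\|f^{n*}\|=O(\lambda^n)$ and $\lambda^{-n}g_n$ is bounded in $L^1$. Hence $\sup g_n\le C\lambda^n$. Since $p$ is fixed and outside $I(f)$, we also have $|g_n(p)|\le C\lambda^n$. Jensen's formula gives
$$T(\psi^u,|u|^n)=T(f^n\circ\psi^u,1)\le C\lambda^n .$$

In rational coordinates on $X$, the lift $\ell$ is given by a meromorphic slope function. The slope at $u\zeta$ is a Möbius function of the slope at $\zeta$, with coefficients that are rational functions of $\psi^u(\zeta)$. So the characteristic of the slope increases by at most $CT(\psi^u,r)+C$ when $r$ is replaced by $|u|r$. Summing over the radii $|u|^j$ proves the second bound. ∎

### 3.3. An algebraicity criterion

Let $\pi:Z\to X$ be a morphism of projective manifolds. Let $\Theta(L,M)\in Z$ depend continuously on a vertical graph $L$ and a horizontal graph $M$ in $\mathbb B$, with $\pi(\Theta(L,M))=L\cap M$.

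**Proposition 3.2.** *Let $\phi^u,\phi^s:\mathbf C\to Z$ be lifts of $\psi^u,\psi^s$ such that $T(\phi^u,|u|^n)$ and $T(\phi^s,|s|^{-n})$ are $O(\lambda^n)$. Assume that*
$$\phi^u(x_\tau)=\phi^s(y_\tau)=\Theta(L,M)$$
*whenever $L\subset W^s(p)$ and $M\subset W^u(p)$ are graphs and $\tau=L\cap M$. Then some algebraic surface in $Z$ contains $\Theta(z)$ for a set of points $z\in\mathcal P$ of positive $\mu$-measure.*

*Proof.* Fix a horizontal graph $M_*\subset W^u(p)$, parametrized by a domain in some disk $\mathbb D_R$. The branches $\mathsf b$ of length $n$ give graphs $M_{\mathsf b}=f^n(M_*\cap\mathsf b)$, parametrized by disjoint domains in $\mathbb D_{R|u|^n}$. The curve $\phi^u$ lifts them to disks $\widehat M_{\mathsf b}\subset Z$. Put
$$m_n=\sum_{\mathsf b}\frac{\mu(\mathsf b\cap\mathcal P_n)}{\mu(\mathcal P)}\,\delta_{M_{\mathsf b}} .$$
By (P3) and mixing, $m_n\to m_{\mathcal M}$, and all the weights are at most $\lambda^{-n}$.

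Let $\vartheta$ be a smooth cutoff function, equal to 1 on $\mathbb D_R$, and set
$$T_n=\lambda^{-n}\phi^u_*\big(\vartheta(u^{-n}\zeta)[\mathbf C]\big).$$
These currents have bounded mass, and $T_n\ge\int[\widehat M]\,dm_n$. By the Cauchy–Schwarz inequality, $dT_n$ has mass $O(\lambda^{-n/2})$. Extracting a subsequence, we may assume that $T_n$ converges to a positive closed current $T$.

By Skorokhod's theorem, the normalized measures $m_n$ are the laws of random graphs $M_n$ that converge almost surely to a graph $M$. By Fatou's lemma, almost surely the areas of the $\widehat M_n$ are bounded along a subsequence. Any such subsequence has a further subsequence that converges, outside a finite set, to a holomorphic lift $\widehat M$ of $M$.

For every vertical graph $L\subset W^s(p)$, the disk $\widehat M_n$ contains $\Theta(L,M_n)$. The leaves of $\operatorname{Supp}m_{\mathcal L}$ are limits of such graphs, and none of them is isolated. By continuity, $\widehat M$ contains $\Theta(L,M)$ for every $L\in\operatorname{Supp}m_{\mathcal L}$. In particular, $\widehat M$ depends only on $M$.

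Hence $\int_{\widehat M}\omega'\le\liminf\int_{\widehat M_n}\omega'$ for every strictly positive $(1,1)$-form $\omega'$. Fatou's lemma then gives $T\ge\int[\widehat M]\,dm_{\mathcal M}$.

The stable leaves are lifted in the same way, and the two families of lifts agree at the crossings. We conclude by Theorem 2.1. ∎

We shall use the following complement, in which $f$ is the original map. Suppose that $\Theta$ extends to a measurable section that is invariant under a birational lift $F$ of $f$. Then **$\Theta_*\mu$ is carried by an irreducible $F$-invariant surface that dominates $X$.** Indeed, $\Theta_*\mu$ is mixing and gives no mass to subvarieties that do not dominate $X$. An irreducible surface of positive mass is therefore periodic. By mixing it has full mass, and so it is invariant.

### 3.4. Holomorphic stable directions

**Proposition 3.3.** *Assume that some holomorphic line field $\ell$ along $W^u_{\rm loc}(p)$ is the stable direction at every point of $H\cap W^u_{\rm loc}(p)$ close to $p$. Then the original map $f$ is integrable.*

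*Proof.* These homoclinic points accumulate at $p$, so $\ell$ is invariant. It extends by iteration to a lift $\phi^u:\mathbf C\to Z=\mathbf P(TX)$, which is the stable direction at every point of $H$.

Let $\phi^s$ be the tangent lift of $\psi^s$, and let $\Theta(L,M)$ be the tangent line to $L$ at $L\cap M$. By Lemma 3.1 and §3.3, the Oseledets stable directions lie almost surely on an irreducible invariant surface $\Sigma\subset\mathbf P(TX)$.

The map induced on $\Sigma$ has dynamical degree $\lambda$, and it preserves the tautological foliation of $\Sigma$. By [CF], a loxodromic birational map that preserves a singular holomorphic foliation is integrable. It remains to show that the degree $k$ of $\Sigma\to X$ is 1.

At a saddle point outside some curve, $\Sigma$ defines $k$ directions that are permuted by the return map. These must be eigendirections, so $k\le2$. If $k=2$, the tautological foliation is tangent to the stable direction at a Zariski dense set of saddles of $\Sigma$, and to the unstable direction at another such set.

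Lift this foliation to the group $G$. Its slope in an invariant frame is a rational function that takes at most two values on the periodic points. So the slope is constant, and the foliation is everywhere stable or everywhere unstable. This contradiction gives $k=1$. ∎

## 4. Concatenation of homoclinic orbits

### 4.1. Passage near the saddle

Put
$$A=u^{-n},\qquad B=s^n .$$
The monomials $x^{j'}y^{k'}$ with $u^{j'}s^{k'}=1$ are the powers of a single monomial $w=x^jy^k$, with $j,k\ge1$. If there is no such relation, we set $w=0$.

For any $K$, there are local coordinates in which $\psi^u(\zeta)=(\zeta,0)$, $\psi^s(\zeta)=(0,\zeta)$ and
$$f(x,y)=\big(ux\,(P_1(w)+O(x^Ky^K)),\ sy\,(P_2(w)+O(x^Ky^K))\big),\tag{4.1}$$
where the $P_i$ are polynomials with $P_i(0)=1$.

To obtain them, start from the form $(ux(1+O(xy)),\,sy(1+O(xy)))$ used in [CD1, §2.2]. Remove the non-resonant monomials up to a very large degree. The remaining unwanted terms $x^iy^l$ with $i<K$ have $l$ large. They are removed for $i=1,\dots,K-1$ in turn, by solving equations $u^i\phi(sy)-\phi(y)=\phi_0(y)$; the series converge because $|u^is^l|<1/2$. The terms with $l<K$ are removed symmetrically.

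An orbit segment $(x_i,y_i)_{0\le i\le n}$ in this chart is determined by $(x_n,y_0)$, which ranges over a fixed bidisk $\mathbb D_\delta^2$. We write
$$x_0=A\,\Phi(x_n,y_0),\qquad y_n=B\,\Psi(x_n,y_0).\tag{4.2}$$
Along the segment, $|x_iy_i|\le C\max(|A|,|B|)$. For large $K$, the remainders in (4.1) thus change $\Phi$ and $\Psi$ by $O(|AB|^2)$.

Without the remainders, the map is a linear map composed with a commuting map tangent to the identity. The iterates of the latter have Taylor coefficients that are polynomial in $n$. Therefore, with $W=A^jx_n^jy_0^k$,
$$\Phi=x_n\Big(1+\sum_{m=1}^Kc_m(n)W^m\Big)+O(|AB|^2),\qquad\Psi=y_0\Big(1+\sum_{m=1}^Kd_m(n)W^m\Big)+O(|AB|^2),$$
where $c_m$ and $d_m$ are polynomials. By Cauchy's estimates, these formulas can be differentiated.

### 4.2. Homoclinic invariants

Let $e=(\psi^u)'$ be the tangent field along $W^u(p)$. Let $\alpha$ be the 1-form along $W^s(p)$ that equals $dx$ on the $y$-axis and satisfies $f^*\alpha=u\alpha$. For $\tau\in H$ we put
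$$\nu_\tau=\alpha(e)(\tau)\in\mathbf C^\times .$$
This number depends only on the orbit of $\tau$. Let $\tilde\nu_\tau$ be the corresponding invariant for $f^{-1}$.

By [CD1, Theorem 6.1 and Lemma 6.2], the orbit of $\tau$ is shadowed by saddles $q_n$ of period $n$, for all large $n$, and
$$u(q_n)\sim\nu_\tau u^n,\qquad s(q_n)\sim\tilde\nu_\tau^{-1}s^n .\tag{4.3}$$
These saddles lie in a horseshoe containing $p$, so they belong to $\mathrm S(f)$.

Let $H^u=\{\sigma\in H:|x_\sigma|<\delta\}$ and $H^s=\{\tau\in H:|y_\tau|<\delta\}$. At $\sigma=(x_\sigma,0)\in H^u$ and at $\tau=(0,y_\tau)\in H^s$, the germs of $W^s(p)$ and $W^u(p)$ are respectively
$$L_\sigma=\{x=\xi(y)\},\qquad M_\tau=\{y=\eta(x)\}.$$
Along these germs,
$$\alpha=a(y)\,(dx-\xi'(y)\,dy),\qquad e=b(x)\,(\partial_x+\eta'(x)\,\partial_y),$$
with $a(0)=\nu_\sigma$ and $b(0)=\nu_\tau$. We set
$$\xi'_\sigma=\xi'(0),\qquad\eta'_\tau=\eta'(0),\qquad\gamma_\sigma=\frac{a'(0)}{a(0)},\qquad\beta_\tau=\frac{b'(0)}{b(0)}.$$

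For large $n$, a unique orbit segment of length $n$ in the chart goes from $M_\tau$ to $L_\sigma$. Its initial point belongs to $H$, and we denote it by $\sigma*_n\tau$. Put
$$\Delta_n(\sigma,\tau)=\log\frac{\nu_{\sigma*_n\tau}}{\nu_\sigma\nu_\tau},$$
and define $\tilde\Delta_n$ in the same way from $\tilde\nu$.

**Lemma 4.1.** *There is an integer $D$ such that, for fixed $\sigma\in H^u$ and $\tau\in H^s$, as $n\to\infty$,*
$$x_{\sigma*_n\tau}-x_\tau=\nu_\tau^{-1}\big(Ax_\sigma+AB\,\xi'_\sigma y_\tau\big)+U^0_n+o(|AB|)\tag{4.4}$$
*and*
$$\begin{aligned}\Delta_n={}&A\beta_\tau x_\sigma+B\gamma_\sigma y_\tau+AB\big(\beta_\tau\xi'_\sigma y_\tau+\gamma_\sigma\eta'_\tau x_\sigma-\xi'_\sigma\eta'_\tau\big)\\&+R_n+U_n+V_n+o(|AB|).\end{aligned}\tag{4.5}$$
*The auxiliary terms tend to 0 and are polynomials of degree at most $D$, as follows:*

- *$U_n^0$ and $U_n$ are polynomials in $x_\sigma$, with coefficients depending on $(n,\tau)$, and they are $o(|A|)$;*
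- *$V_n$ is a polynomial in $y_\tau$, with coefficients depending on $(n,\sigma)$, and it is $o(|B|)$;*
- *$R_n$ is a polynomial in $(x_\sigma,y_\tau)$, with coefficients depending only on $n$.*

*The quantity $\tilde\Delta_n$ has an expansion of the form (4.5), with other $\beta,\gamma,R,U,V$ and the same term $-\xi'_\sigma\eta'_\tau$.*

*Proof.* The segment is determined by the equations $x_n=\xi(B\Psi)$ and $y_0=\eta(A\Phi)$. Differentiate (4.2) along $M_\tau$ and evaluate $A\,\alpha(df^n e)$. With subscripts denoting partial derivatives, this gives
$$\nu_{\sigma*_n\tau}=a(y_n)\,b(x_0)\,\frac{(1-A\eta'\Phi_2)(1-B\xi'\Psi_1)-AB\,\xi'\eta'\,\Phi_1\Psi_2}{\Phi_1},$$
where $\xi'=\xi'(y_n)$ and $\eta'=\eta'(x_0)$.

Insert the expansions of $\Phi$ and $\Psi$. Then expand the logarithm in $A$ and $B$, treated as independent variables. The coefficients are polynomial in $n$. So all monomials are $o(|AB|)$, except $AB$ and a bounded number of pure powers.

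When $B=0$, we have $x_n=x_\sigma$ and $y_n=0$. Hence the coefficient of $A^i$ depends on $\sigma$ only through $x_\sigma$, and polynomially. Likewise, the coefficient of $B^i$ depends on $\tau$ only through $y_\tau$. The terms with $i\ge2$ go into $U_n$ and $V_n$.

It remains to compute the coefficients of $A$, $B$ and $AB$. If we ignore $W$, then
$$x_0=Ax_\sigma+AB\,\xi'_\sigma y_\tau+\cdots,\qquad y_n=By_\tau+AB\,\eta'_\tau x_\sigma+\cdots,$$
and we obtain the first line of (4.5). The monomial $W$ contributes to these coefficients only if $j=1$, and it then accounts for the only factor $A$. So $\tau$ enters such a contribution only through $y_\tau$, polynomially. The contribution to $A$ is $R_n$, and the contribution to $AB$ goes into $V_n$.

Formula (4.4) follows in the same way from $x_{\sigma*_n\tau}-x_\tau=\int_0^{x_0}dx/b(x)$; here $W$ always comes with a second factor $A$. The last assertion is the lemma for $f^{-1}$. ∎

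We say that $H^u$ is *collinear* if all the $x_\sigma$ lie on a real line through 0, and similarly for $H^s$ and the $y_\tau$.

We shall repeatedly let $n\to\infty$ along a sequence on which $A/|A|$, $B/|B|$ or $AB/|AB|$ tends to 1. Such sequences exist by compactness of the circle.

### 4.3. Proof of Theorem D

Theorem D follows at once from the next statement.

**Lemma 4.2.** *Assume that $\xi'_\sigma=P(x_\sigma)$ for all $\sigma\in H^u$ close to $p$, where $P$ is real-analytic near 0. Then $f$ is integrable.*

*Proof.* By Proposition 3.3, it is enough to replace $P$ by a holomorphic function. If $H^u$ is collinear, we take the holomorphic extension of the restriction of $P$ to the line. So assume that $H^u$ is not collinear.

Fix $\sigma_0\in H^u$ close to $p$, and $m$ such that $\tau=f^m(\sigma_0)\in H^s$. For $\sigma\in H^u$, put $\sigma_n=f^{-m}(\sigma*_n\tau)$. The point $\sigma*_n\tau\in M_\tau$ has first coordinate $Ax_\sigma+o(|A|)$. By (4.2), the stable direction there makes an angle $o(|A|)$ with the vertical. Since $f^{-m}$ is holomorphic near $\tau$, there are $c_1\neq0$ and $c_2$, independent of $\sigma$, such that
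$$x_{\sigma_n}=x_{\sigma_0}+c_1Ax_\sigma+o(|A|),\qquad\xi'_{\sigma_n}=\xi'_{\sigma_0}+c_2Ax_\sigma+o(|A|).$$
The $x_\sigma$ span $\mathbf C$ over $\mathbf R$. It follows that $\bar\partial P(x_{\sigma_0})=0$.

The first expansion also shows that if a real-analytic function vanishes at all the $x_\sigma$ near 0, then so does its differential. By induction all its derivatives vanish at 0, so it is zero. Applying this to $\bar\partial P$, we see that $P$ is holomorphic. ∎

## 5. Lyapunov exponents of saddle points

### 5.1. Proof of Theorem A

Suppose that $f$ is integrable. Then all periodic orbits that meet a suitable Zariski open set have the exponents of the affine model. The other periodic orbits are finite in number or lie on periodic curves. No point of $\mathrm S(f)$ lies on a periodic curve, since both of its invariant manifolds are Zariski dense. So (1) implies (2), and (2) clearly implies (3).

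Assume (3), and let $S_0\subset\mathrm S(f)$ be the cofinite set where it holds.

**Step 1: choice of the saddle.** If $u(q)/s(q)$ is non-real for some $q\in S_0$, we take $p=q$. Otherwise we take any $p\in S_0$.

By (4.3), $\log|\nu_\tau|\in c\mathbf Z$ for every $\tau\in H$. Since $\Delta_n\to0$, for each pair $(\sigma,\tau)$ we get
$$\operatorname{Re}\Delta_n=0\quad\text{for large }n.\tag{5.1}$$
If $u/s$ is real, then this ratio is real at every point of $S_0$. In that case (4.3) shows that $\nu_\tau\tilde\nu_\tau$ is always real, and so
$$\operatorname{Im}(\Delta_n+\tilde\Delta_n)=0\quad\text{for large }n.\tag{5.2}$$

**Step 2: tests.** A *test of degree $d$* on $H^u$ is a finite real linear combination $\Lambda$ of evaluations that annihilates the polynomials of degree at most $d$ in $(x_\sigma,\overline{x_\sigma})$. Tests $\Lambda'$ on $H^s$ are defined with $y_\tau$. By linear algebra, a function that is annihilated by all tests of degree $d$ is such a polynomial.

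By Lemma 4.2, applied to $f$ or to $f^{-1}$, it suffices to show that $\xi'$ or $\eta'$ is a polynomial. It is therefore enough to prove that
$$\Lambda(\xi')\,\Lambda'(\eta')=0\tag{5.3}$$
for all tests of degree $D+1$. We distinguish three cases.

**Step 3: neither $H^u$ nor $H^s$ is collinear.** Apply a test $\Lambda'$ of degree $D$ to (4.5). It annihilates $R_n$, $V_n$ and $B\gamma_\sigma y_\tau$. So (5.1) gives
$$\operatorname{Re}\big(Ax_\sigma\Lambda'(\beta)\big)=o(|A|).$$
Hence $\operatorname{Re}(x_\sigma\Lambda'(\beta))=0$ for all $\sigma$, and $\Lambda'(\beta)=0$. Thus $\beta$ is a polynomial of degree at most $D$ in $(y_\tau,\overline{y_\tau})$. Symmetrically, $\gamma$ is a polynomial of degree at most $D$ in $(x_\sigma,\overline{x_\sigma})$.

Now apply $\Lambda\otimes\Lambda'$, with tests of degree $D+1$. Only one term of (4.5) survives, and we get
$$\operatorname{Re}\big((s/u)^n\Lambda(\xi')\Lambda'(\eta')\big)=o(|s/u|^n).$$
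If $s/u$ is non-real, the phases of $(s/u)^n$ have two cluster values that are independent over $\mathbf R$. This proves (5.3).

If $s/u$ is real, we obtain only that the real part of $\Lambda(\xi')\Lambda'(\eta')$ vanishes. We then repeat the argument with (5.2). The sum $\Delta_n+\tilde\Delta_n$ has an expansion of the form (4.5), with the term $-2\xi'_\sigma\eta'_\tau$. So the imaginary part vanishes as well, and (5.3) holds.

**Step 4: $H^u$ is collinear.** Then $u$ is real, and all the $x_\tau$, for $\tau\in H$, lie on one real line. The leading term of (4.4) shows that every $\nu_\tau$ is real. Together with (5.1), this gives $\Delta_n=0$ for large $n$.

We run the argument of Step 3 without taking real parts. It gives $x_\sigma\Lambda'(\beta)=0$ and $y_\tau\Lambda(\gamma)=0$, and then (5.3).

**Step 5: $H^s$ is collinear and $H^u$ is not.** Rescale $\psi^s$ so that all the $y_\tau$ are real. Then $s$ is real. Formula (4.4) for $f^{-1}$ reads
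$$y_{f^n(\sigma*_n\tau)}-y_\sigma=\tilde\nu_\sigma^{-1}\big(By_\tau+AB\,\eta'_\tau x_\sigma\big)+V_n^0+o(|AB|),$$
where $V^0_n=o(|B|)$ is a polynomial in $y_\tau$. The left-hand side is real, so $\tilde\nu_\sigma$ is real.

Applying a test $\Lambda'$, we get $\operatorname{Im}(Ax_\sigma\Lambda'(\eta'))=o(|A|)$ for all $\sigma$. Since $H^u$ is not collinear, $\Lambda'(\eta')=0$. This completes the proof. ∎

### 5.2. Affine surfaces

*Proof of Corollary B.* We may assume that $X_0\not\simeq\mathbf C^\times\times\mathbf C^\times$. By Abboud [Ab], $X_0$ then has a completion with two distinct points $p_\pm$ at infinity, such that, after replacing $f$ by an iterate:

- $f^{\pm1}$ is holomorphic at $p_\pm$, and $p_\pm$ is an attracting fixed point of $f^{\pm1}$;
- $f^{\pm1}$ contracts the divisor at infinity to $p_\pm$, and its only indeterminacy point is $p_\mp$.

Resolve the singularities of $X_0$ equivariantly. The Bedford–Diller condition holds because $I(f^{-1})=\{p_+\}$ is fixed by $f$. By Theorem A, $f$ is integrable.

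The group $G$ is not an abelian surface: otherwise almost every orbit would be dense, whereas $p_+$ attracts an open set. So $G=\mathbf C^\times\times\mathbf C^\times$.

The linear part of $\Gamma$ is a finite group normalized by a hyperbolic matrix of $\mathsf{GL}_2(\mathbf Z)$, so it is contained in $\{\pm\mathrm{id}\}$. Dividing first by the translations in $\Gamma$, we see that $Y_0=G/\Gamma$ is one of the two surfaces of the statement. It remains to show that the birational conjugacy $X_0\dashrightarrow Y_0$ is an isomorphism.

Consider the prime divisors of either surface that do not correspond to divisors of the other. They are finite in number, hence periodic. A hyperbolic monomial map has no periodic curve in $G$, so there is no such divisor on $Y_0$. By normality, $\mathcal O(X_0)\subset\mathcal O(Y_0)$.

Such a divisor on $X_0$ defines a periodic valuation, which we extend to $\mathbf C(G)$. Its restriction to the lattice of characters is a linear form fixed by a power of a hyperbolic matrix, so it is zero. The valuation is thus non-negative on $\mathcal O(Y_0)$. By normality again, $\mathcal O(Y_0)\subset\mathcal O(X_0)$. ∎

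**Remark 5.1.** Suppose that $\operatorname{Supp}\mu$ is a hyperbolic basic set and that $f$ is not integrable. By Theorem A and Livšic's theorem, $\mu$ is not the equilibrium state given by Bowen's equation. Its unstable dimension is therefore strictly smaller than the Hausdorff dimension of the unstable slices. For the Fibonacci trace map, this inequality is due to Damanik, Gorodetski and Yessen [DGY].

## 6. Smooth conjugacies

We now prove Theorem C. The maps $f$ and $g$ have the same entropy, hence the same dynamical degree. A loxodromic automorphism of a projective surface has a unique measure of maximal entropy [Ca], so $h_*\mu_f=\mu_g$.

If $f$ is integrable, all but finitely many of its saddles have the same exponent, because its periodic curves are finite in number and carry finitely many saddles. The same then holds for $g$, which is integrable by Theorem A. So we assume that $f$ is not integrable.

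**Step 1: the unstable manifold.** Take $p\in\mathrm S(f)$ with a non-real multiplier. Inverting $f$ and $g$ if necessary, we may assume that this multiplier is $u$. We mark with a dagger the objects attached to the saddle $h(p)$ of $g$. Since $h$ is $C^1$, we have $|u^\dagger|=|u|$ and $|s^\dagger|=|s|$.

In the unstable parametrizations, $h$ induces a $C^1$ map $h^u$ of $\mathbf C$ with
$$h^u(\zeta)=(u^\dagger)^n\,h^u(u^{-n}\zeta).$$
Letting $n\to\infty$ shows that $h^u$ is $\mathbf R$-linear. As $u$ is not real, $h^u$ is $\mathbf C$-linear or antilinear. After replacing $g$ by $\overline g$ if necessary and rescaling, we have $h^u=\mathrm{id}$. Thus $u^\dagger=u$, and $x^\dagger_\tau=x_\tau$ for all $\tau\in H$.

**Step 2: the stable manifold.** Shrink the chart at $p$ so that $h$ maps it into the chart at $h(p)$. Then $h$ respects the operation $\sigma*_n\tau$. So the left-hand sides of (4.4) for $f$ and for $g$ are equal. The leading terms give $\nu_\tau^\dagger=\nu_\tau$.

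Take $D$ large enough for both maps. By Lemma 4.2, $\xi'$ is not a polynomial in $(x_\sigma,\overline{x_\sigma})$. So there is a test $\Lambda$ of degree $D$ with $\Lambda(\xi')\ne0$. Applying it to both expansions, we get
$$s^n\,y_\tau\,\Lambda(\xi')=(s^\dagger)^n\,y_\tau^\dagger\,\Lambda(\xi'^{\dagger})+o(|s|^n).$$
Hence $s^\dagger=s$, and $y^\dagger_\tau/y_\tau$ does not depend on $\tau\in H^s$. After rescaling, and by invariance, $y_\tau^\dagger=y_\tau$ for all $\tau\in H$.

**Step 3: algebraization.** Put
$$Z=X\times Y,\qquad\phi^u=(\psi^u,\psi^{u\dagger}),\qquad\phi^s=(\psi^s,\psi^{s\dagger}),\qquad\Theta(z)=(z,h(z)).$$
By Steps 1 and 2 and Lemma 3.1, Proposition 3.2 applies. So $\Theta_*\mu_f$ is carried by an irreducible surface $\Sigma$ that is invariant under the original map $f\times g$. This surface dominates $X$. It also dominates $Y$, because $\mu_g$ gives no mass to curves.

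Let $k$ be the degree of $\pi:\Sigma\to X$. The map $f\times g$ induces an automorphism of an equivariant desingularization of $\Sigma$, with entropy $\log\lambda$. The invariant measures $\Theta_*\mu_f$ and $\frac1k\pi^*\mu_f$ both project to $\mu_f$. So both have maximal entropy, and they coincide.

The first measure has one atom in almost every fiber of $\pi$, and the second has $k$. Thus $k=1$. Symmetrically, $\Sigma\to Y$ has degree 1. So $\Sigma$ is the graph of a birational conjugacy that agrees with $h$ almost everywhere. ∎

**Remark 6.1.** The non-real multiplier is used only to make $h^u$ complex linear or antilinear on the set of the $x_\tau$. This also holds when $H^u$ is collinear, and symmetrically when $H^s$ is. The case we leave open is that of a map whose multipliers on $\mathrm S(f)$ are all real, while neither $H^u$ nor $H^s$ is collinear. In one variable, the theorem of Eremenko and van Strien [EvS] shows that the corresponding maps are Lattès examples. Our arguments also do not cover non-projective K3 surfaces, since Theorem 2.1 uses polynomials.
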